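\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[linkcolor=blue,colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Coro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\bpm}{\begin{pmatrix}}
\newcommand{\epm}{\end{pmatrix}}
\newcommand{\bsm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}
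\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}

\title[Dedekind sums with a single denominator]{Dedekind sums with a single denominator and equidistribution mod 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Real multiples of Dedekind sums are known to be equidistributed mod 1 when both numerator and denominator vary. We prove that the numerators of a single denominator suffice, for all but $X^{o(1)}$ denominators up to $X$. The same holds for the Dedekind symbols of congruence groups and for the conjecture of Mazur and Rubin on modular symbols mod $p$. The underlying result is that individual Kloosterman sums, formed with any multiplier system of any real weight on a congruence group, exhibit cancellation outside a set of moduli of subpolynomial size.
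\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the fractional parts of the Dedekind sums
$$
s(a;c)\ =\ \sum_{n=1}^{c-1}\left(\frac nc-\frac12\right)\left(\left\{\frac{na}{c}\right\}-\frac12\right)\qquad (c\in\N,\ (a,c)=1)
$$
when only the numerator $a$ is allowed to vary.

Vardi \cite{Var} proved that, for every real $t\neq0$, the numbers $t\,s(a;c)$ with $0\le a<c\le X$ become equidistributed mod 1 as $X\to\infty$. Myerson \cite{Mye} did the same for the pairs $(a/c,\,t\,s(a;c))$, and Burrin \cite{Bur} defined Dedekind symbols for all non-cocompact lattices and extended Vardi's theorem to them. These proofs identify the Weyl sum for the denominator $c$ with one of Selberg's Kloosterman sums
$$
S(m,n;c,\chi)\ =\ \sum_{\substack{0\le a,d<c\\ \gamma=\bsm a&*\\c&d\esm\in\Gamma}}\overline{\chi(\gamma)}\ e\left(\frac{(m-\alpha)a+(n-\alpha)d}{c}\right).
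$$
Here $e(x)=e^{2\pi ix}$, $\chi$ is a multiplier system of real weight for $\Gamma$, and $\alpha\in[0,1)$ is defined by $\chi\bsm1&1\\&1\esm=e(-\alpha)$. The cancellation then comes from the estimate of Goldfeld and Sarnak \cite{GS} for the sum of $S(m,n;c,\chi)/c$ over $c\le X$.

One expects the sum over $c$ to be unnecessary. When $2t\in\Z$ this follows from Weil's bound. For other $t$ the sums are not of algebraic type, and no nontrivial bound on a single one of them seems to be known. The Goldfeld--Sarnak estimate has error term $O(X^{1/3+\eps})$ and says nothing about fewer than $X^{1/3}$ consecutive denominators. In related problems, the circle method of Bourgain and Kontorovich \cite{BK} treats individual integers up to $X$ with $O(X^{1-\delta})$ exceptions.

There has been recent progress on the distribution at large scale. With a single denominator, El-Baz, Str\"ombergsson and Wu \cite{ESW} obtain the Cauchy law for $s(a;c)/\log c$, and Kim and Lee \cite{KL} obtain the Gaussian law for modular symbols. Both arguments discard a block of digits in the middle of the continued fraction of $a/c$. This is not possible mod 1, where every digit matters.

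Call a set of positive integers \emph{negligible} if it has $O_\eps(X^\eps)$ elements up to $X$ for every $\eps>0$. We will prove that the $\varphi(c)$ numbers $t\,s(a;c)$ become equidistributed mod 1 as $c\to\infty$ outside a negligible set.

We work in a setting that covers Dedekind symbols and modular symbols at once. Let $E_2(z)=1-24e(z)-\cdots$ be the Eisenstein series of weight two, and let $N\ge3$. We call $h$ \emph{admissible of level $N$} if
$$
h\ =\ \frac{k}{12}E_2+h_0,
$$
where $k\in\R$ and $h_0$ is a modular form of weight two for $\Gamma(N)$ whose constant terms at all cusps are real. Its \emph{symbol} is
$$
\cS_h(a/c)\ =\ \int_{a/c}^{i\infty}\re\big(h(z)\,dz\big),
$$
taken along the vertical line. For $h=E_2/12$ this is $s(a;c)$, and for a cusp form it is a modular symbol. To $h_0$ we attach the unitary character
$$
\chi_{h_0}(\gamma)\ =\ e\left(\re\int_z^{\gamma z}h_0(w)\,dw\right)\qquad(\gamma\in\Gamma(N)).
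$$
We say that $h$ is \emph{classical} if $2k\in\Z$ and $\chi_{h_0}$ is trivial on some congruence subgroup. These are the cases to which Weil's bound applies. In all other cases, the dilates of $h$ are independent in a strong and uniform sense.

\begin{Thm}\label{gap thm}
Let $h$ be admissible of level $N$ and not classical, and let $\ell_1\neq\ell_2$ be primes congruent to $1$ mod $N$. There is $\lambda_0>0$ with the following property. Let $R$ be a nonempty finite set of integers of the form $\ell_1^i\ell_2^j$. For $r\in R$, let $b_r\in\Q$ and $\epsilon_r=\pm1$, with $\sum\epsilon_r=0$. Put
$$
h^*(z)\ =\ \sum_{r\in R}\epsilon_r\, r\,h(rz+b_r).
$$
Then, for every $M$ such that $h^*$ is modular for $\Gamma(M)$, the spectrum of the Laplacian on $L^2(\Gamma(M)\backslash\h,\chi_{h^*})$ lies in $[\lambda_0,\infty)$.
\end{Thm}

What matters is that $\lambda_0$ does not depend on the number of terms. We use this to bound exponential sums. Fix $\tau\in\SL(2,\Z)$ and $\mu,\nu\in\Z$, and let $U=\bsm1&N\Z\\&1\esm$. For $c\in\N$, let $\Omega(c)$ be the set of double cosets $U\bsm a&*\\c&d\esm U$ contained in $\Gamma(N)\tau$. Set
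\begin{align}\label{K def}
\cK(c)\ =\ \frac{1}{\abs{\Omega(c)}}\sum_{\Omega(c)}e\left(\cS_h\left(\frac ac\right)+\frac{\mu a+\nu d}{Nc}\right),
\end{align}
and $\cK(c)=0$ if $\Omega(c)$ is empty. The following is our main estimate.

\begin{Thm}\label{main thm}
Let $h$ be admissible of level $N$ and not classical. There are constants $C$ and $X_0$, depending on $h,N,\tau,\mu,\nu$, such that for all $X\ge X_0$ and $0<\rho\le1/2$,
$$
\#\{c\le X:\abs{\cK(c)}\ge\rho\}\ \le\ X^{C\log(1/\rho)/\log\log X}.
$$
\end{Thm}

For the rest of the introduction, $\Gamma<\SL(2,\Z)$ is a congruence subgroup containing $\pm\bsm1&\Z\\&1\esm$.

\begin{Coro}\label{Kloosterman cor}
Let $\chi$ be any multiplier system of any real weight for $\Gamma$, and let $m,n\in\Z$ with $(m-\alpha,n-\alpha)\neq(0,0)$. There is $\delta>0$ such that, for every $\eps\in(0,1)$,
$$
\abs{S(m,n;c,\chi)}\ \le\ \frac{\varphi(c)}{(\log X)^{\delta\eps}}
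$$
for all but $O_\eps(X^\eps)$ moduli $c\le X$.
\end{Coro}

We now state the equidistribution results. Let $E/\Q$ be an elliptic curve of conductor $N_E$, with newform $f$. Its modular symbols $[x]^\pm\in\Q$ are defined by
$$
2\pi i\int_x^{i\infty}f(z)\,dz\ =\ [x]^+\,\Omega^++i\,[x]^-\,\Omega^-\qquad(x\in\Q),
$$
where $\Omega^+,\Omega^->0$ generate the real and the imaginary parts of the periods of $2\pi if(z)\,dz$ on $\Gamma_0(N_E)$.

\begin{Thm}\label{equi thm}
\leavevmode
\begin{enumerate}
\item Let $\cS$ be the Dedekind symbol of $\Gamma$ at infinity, as defined in \cite{Bur}, and let $t\neq0$ be real. There is a negligible set $\mathcal X$ such that the points
$$
\left(\frac ac,\ t\,\cS\left(\frac ac\right)\right),\qquad 0\le a<c,\quad \bpm a&*\\c&*\epm\in\Gamma,
$$
become equidistributed in $(\R/\Z)^2$ as $c\to\infty$ through the lower left entries of $\Gamma$ that are not in $\mathcal X$. In particular, this holds for $\cS(a/c)=s(a;c)$.
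\item Let $p$ be an odd prime such that $E[p]$ is irreducible, and let $n\ge1$. There is a negligible set $\mathcal X$ such that the pairs
$$
\big([a/c]^+,\,[a/c]^-\big),\qquad a\in(\Z/c\Z)^\times,
$$
become equidistributed in $(\Z/p^n\Z)^2$ as $c\to\infty$ outside $\mathcal X$.
\end{enumerate}
\end{Thm}

Both statements therefore hold for almost all denominators in \emph{every} interval $[X,X+X^\eps]$, and for almost all values of any nonconstant polynomial from $\N$ to $\N$.

Mazur and Rubin conjectured that modular symbols with a single denominator are equidistributed mod $p$; see \cite[Conjecture B]{LS}. This is known on average over $c\le X$, by Lee and Sun \cite{LS} and by Constantinescu and Nordentoft \cite{CN}. The latter also treat single denominators in some Eisenstein cases. For denominators that are powers of a fixed prime, He and Yan \cite{HY} show that every admissible residue occurs.

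We expect the exceptional sets in Theorem \ref{equi thm} to be unnecessary, but we do not prove this. In particular, we obtain nothing for the powers of a fixed prime, which form a negligible set. We also make no claim about general non-congruence lattices.

Here is the idea of the proof of Theorem \ref{main thm}. Suppose that $\cK(c)$ is large for $Y$ moduli, and join two cusps by an edge if they are at one of the corresponding distances. The symbol is then biased on the edges. Multiplication by $r$ permutes the numerators of a given denominator, so all dilates $\cS_h(ra/c)$ are biased as well, and a positivity argument carries this joint bias from edges to long walks. Since there are $Y$ moduli, each step of a walk can advance a hyperbolic distance $2\log Y$. After $O(\log X/\log Y)$ steps, the biased endpoints are too numerous to be compatible with Theorem \ref{gap thm}.

Some of these devices are borrowed. Exploiting the substitution $a\mapsto ra$ goes back to Kloosterman, and playing a high multiplicity against a lattice point count is the method of Sarnak and Xue \cite{SX}. The fractions of one denominator make up the square root of all fractions of that height, and the gain from slightly exceeding this number is modelled on the collapse of Gromov's random groups above density $1/2$ \cite{Gro}. Proposition \ref{Ihara} is a form of Ihara's lemma. Closely related statements for characters of finite order appear in \cite[\S4]{CDT} and \cite[Prop.~2.5]{HY}.

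\section{Preliminaries}

We collect here what we need on symbols, on the spectrum of the Laplacian and on congruence subgroups. The average over a finite set is written $\E$. A \emph{congruence character} is a unitary character that is trivial on some $\Gamma(M)$.

\subsection*{Symbols as line integrals}

Since $E_2(z)-3/(\pi y)$ transforms with weight two, the real $1$-form
$$
\omega_h\ =\ \re\big(h(z)\,dz\big)-\frac{k}{4\pi}\frac{dx}{y}
$$
is $\Gamma(N)$-invariant. It is closed exactly when $k=0$. For $\sigma\in\SL(2,\Z)$, we have
\begin{align}\label{cusp exp}
\sigma^*\omega_h\ =\ \left(\kappa_\sigma-\frac{k}{4\pi y}\right)dx+O\big(e^{-2\pi y/N}\big)\qquad(y\to\infty),
\end{align}
where the real number $\kappa_\sigma$ depends only on $\Gamma(N)\sigma$. Hence $\omega_h$ can be integrated along the geodesic between any two cusps, and $\cS_h(a/c)=\int_{a/c}^{\infty}\omega_h$. Integrals between cusps are always taken along geodesics.

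Let $\cH$ be the space of all forms $\omega_h$, of all levels, and let $\cH^0$ be the subspace of closed forms. Each $\theta\in\cH^0$ has a character $\chi_\theta(\gamma)=e(\int_z^{\gamma z}\theta)$, defined on every $\Gamma(M)$ that preserves $\theta$. Let $\cC\subset\cH^0$ be the subgroup of those $\theta$ for which $\chi_\theta$ is a congruence character. Write $\omega_\eta$ for the form attached to $E_2/12$. Then $h$ is classical if and only if
$$
\omega_h\ \in\ \tfrac12\Z\,\omega_\eta+\cC,
$$
and in that case we also call $\omega_h$ classical. The group $\GL^+(2,\Q)$ acts on $\cH$ by pullback. This action preserves $\cC$ and the parameter $k$.

Let $\Theta$ be a primitive of $\re(h_0\,dz)$. For $\gamma\in\SL(2,\Z)$, put $\phi_0(\gamma)=\lim_{y\to\infty}\Theta(\gamma(iy))$, and normalize $\Theta$ so that $\phi_0(I)=0$. Then
\begin{align}\label{phi0}
e\big(\phi_0(\gamma'\gamma)\big)\ =\ \chi_{h_0}(\gamma')\,e\big(\phi_0(\gamma)\big)\qquad(\gamma'\in\Gamma(N)).
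\end{align}
If $\gamma=\bsm a&b\\c&d\esm$ with $c>0$, then $\gamma$ maps the vertical line over $-d/c$ to the one over $a/c$. Evaluating $\Theta$ and $\arg\eta$ at the two ends of this line gives
\begin{align}\label{symbol formula}
\cS_h\left(\frac ac\right)\ =\ \frac{\kappa_Ia+\kappa_\gamma d}{c}-\frac{k}{12}\Phi(\gamma)-\phi_0(\gamma).
\end{align}
Here $\Phi(\gamma)=(a+d)/c-12s(a;c)$ is the integer in Dedekind's transformation law for $\log\eta$ \cite{RG}.

The same computation applies to the function $f_1$ of \cite[Thm.~1]{Bur}, for a congruence group $\Gamma$ as in the introduction. The function $h=f_1'/(2\pi if_1)$ is admissible with $k=1$, its symbol is the Dedekind symbol of $\Gamma$, and
\begin{align}\label{kappa Gamma}
\kappa_\gamma\ =\ \frac{\vol(\Gamma\backslash\h)}{4\pi}\ \neq\ 0\qquad(\gamma\in\Gamma).
\end{align}

\subsection*{Double cosets}

Let $(a_0,c_0)$ be the first column of $\tau$. The set $\Omega(c)$ is empty unless $c\equiv c_0$ mod $N$. In that case it is parametrized by the classes $a$ mod $Nc$ with $a\equiv a_0$ mod $N$ and $(a,c)=1$. A double coset is also determined by $d$ mod $Nc$. In particular,
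\begin{align}\label{Omega size}
\varphi(c)\ \le\ \abs{\Omega(c)}\ \le\ N\varphi(c).
\end{align}

\subsection*{Spectral theory}

We use two standard facts. For a unitary character $\chi$ of $\Gamma(M)$, the spectrum of the Laplacian on $L^2(\Gamma(M)\backslash\h,\chi)$ is discrete below $1/4$ \cite{Hej}. For trivial $\chi$, the spectrum on the orthogonal complement of the constants lies in $[3/16,\infty)$, by Selberg's theorem \cite{Sel}.

Let $B(z,T)$ be the hyperbolic ball of radius $T$ about $z$. On $B(i,T)$ we have $y\le e^T$ and $x^2\le2y\cosh T$. Thus, for $1/2<\vartheta\le1$,
\begin{align}\label{ball}
\int_{B(z,T)}y^\vartheta\,\frac{dx\,dy}{y^2}\ \ll_\vartheta\ e^{\vartheta T}(\im z)^\vartheta.
\end{align}
Let $\mathbf 1_T(z,w)$ be the indicator function of $\dist(z,w)\le T$, and let $\mathbf k_T=\mathbf 1_1*\mathbf 1_{T+2}*\mathbf 1_1$. Then $\mathbf k_T\gg\mathbf 1_T$.

\begin{lm}\label{count}
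Let $M\ge3$ and $1/2<\vartheta\le1$. Suppose that the spectrum on $L^2(\Gamma(M)\backslash\h,\chi)$ lies in $[\vartheta(1-\vartheta),\infty)$. Let $D\ge1$, and let $z,w$ be $\SL(2,\Z)$-translates of points with imaginary part $1/D$. Then, for $T\ge 1$,
$$
\sum_{\gamma\in\Gamma(M)}\overline{\chi(\gamma)}\,\mathbf k_T(z,\gamma w)\ \ll_\vartheta\ D\,e^{\vartheta T}.
$$
\end{lm}

\begin{proof}
Put $F_w=\sum_\gamma\chi(\gamma)\mathbf 1_1(\cdot,\gamma w)$. The sum is the complex conjugate of $\langle\mathbf 1_{T+2}*F_w,F_z\rangle$, the inner product being taken with respect to hyperbolic area. Every $\SL(2,\Z)$-translate of $w$ has imaginary part at most $D$. Therefore
$$
\|F_w\|^2\ \ll\ \#\{\gamma\in\SL(2,\Z):\dist(w,\gamma w)\le2\}\ \ll\ D,
$$
and similarly for $z$. At the point $\zeta(1-\zeta)$ of the spectrum, convolution with $\mathbf 1_{T+2}$ acts by the scalar $\int_{B(i,T+2)}y^{\zeta-2}\,dx\,dy$. For real $\zeta$, this integral is convex and symmetric about $1/2$. As we may take $1/2\le\re\zeta\le\vartheta$, the operator norm is $O(e^{\vartheta T})$ by (\ref{ball}).
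\end{proof}

\subsection*{Congruence subgroups}

We will use the following results.
\begin{enumerate}
\item[(C1)] Let $\ell\nmid M$ be prime, and let $G(M)$ be the kernel of reduction mod $M$ on $\SL(2,\Z[1/\ell])$. Then $G(M)$ is the amalgamated product of
$$
G_1(M)=\Gamma(M)\qquad\text{and}\qquad G_2(M)=\bsm\ell&\\&1\esm^{-1}\Gamma(M)\bsm\ell&\\&1\esm
$$
along $G_0(M)=\Gamma(M)\cap\Gamma_0(\ell)$ \cite[II.1.4]{Trees}. It has finite abelianization, and each of its subgroups of finite index contains some $G(M')$ \cite{Men,Ser}.
\item[(C2)] The Schur multiplier $H^2(\SL(2,\Z/M\Z),\R/\Z)$ has order $2$ if $4\mid M$, and is trivial otherwise \cite{Bey}.
\item[(C3)] Open subgroups of $\SL(2,\widehat\Z)$ have only finitely many continuous characters, and for $\ell\ge5$ the group $\SL(2,\Z_\ell)$ has no nontrivial one.
\item[(C4)] If a cusp form of integral weight for $\Gamma(M)$ has rational Fourier coefficients, then their denominators are bounded \cite[Thm.~3.52]{Shi}.
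\end{enumerate}
Every element of $\cH$ is fixed by a congruence subgroup. By strong approximation, the action of $\SL(2,\Q)$ on $\cH$ and on $\cH/\cC$ therefore extends to an action of $\SL(2,\mathbb A_f)$ with open stabilizers, where $\mathbb A_f$ is the ring of finite adeles.

\section{Proof of Theorem \ref{gap thm}}

For $\theta\in\cH^0$, let $\lambda(\theta)$ be the infimum, over all $M$ such that $\Gamma(M)$ preserves $\theta$, of the bottom of the spectrum on $L^2(\Gamma(M)\backslash\h,\chi_\theta)$. The bottom of the spectrum cannot increase on passing to a subgroup of finite index. Hence
\begin{align}\label{lambda inv}
\lambda(\pm g^*\theta)\ =\ \lambda(\theta)\qquad(g\in\GL^+(2,\Q)).
\end{align}
We will show that smallness of $\lambda$ survives taking differences, and that two differences reduce every form in the theorem to one fixed form.

\subsection*{Small eigenvalues}

\begin{lm}\label{small ev}
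There is an absolute constant $\eps_0>0$ such that the following hold for $\theta,\theta'\in\cH^0$.
\begin{enumerate}
\item If $\lambda(\theta),\lambda(\theta')<\eps\le\eps_0$, then $\lambda(\theta-\theta')<16\eps$.
\item If $\theta\notin\cC$, then $\lambda(\theta)>0$.
\end{enumerate}
\end{lm}

\begin{proof}
In this proof, we normalize $\Gamma(M)\backslash\h$ to have measure $1$. Suppose that $F$ and $F'$ transform by unitary characters $\chi$ and $\chi'$ of $\Gamma(M)$, that they have norm $1$, and that $\|\nabla F\|^2,\|\nabla F'\|^2<\eps$. The function $\abs F$ is invariant and $\abs{\nabla\abs F}\le\abs{\nabla F}$, so Selberg's theorem gives $\|\abs F-1\|\ll\sqrt\eps$. The truncation $F_\flat=F/\max(1,\abs F)$ still transforms by $\chi$, and
$$
\abs{F_\flat}\le1,\qquad\abs{\nabla F_\flat}\le\abs{\nabla F},\qquad\|F-F_\flat\|+\|1-\abs{F_\flat}\|\ \ll\ \sqrt\eps.
$$
The same applies to $F'$. So $G=F_\flat\overline{F'_\flat}$ transforms by $\chi\overline{\chi'}$ and, if $\eps_0$ is small enough,
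\begin{align}\label{G}
\|G\|\ge\frac12,\qquad\|\nabla G\|^2<4\eps,\qquad\int G\ =\ \langle F,F'\rangle+O(\sqrt\eps).
\end{align}
This proves (1).

For (2), fix $M_0$ such that $\Gamma(M_0)$ preserves $\theta$. Let $M$ be a multiple of $M_0$, and suppose that the bottom $\lambda$ of the spectrum on $L^2(\Gamma(M)\backslash\h,\chi_\theta)$ is less than $\eps_0$. Then $\lambda$ is an eigenvalue. It is simple, because two orthonormal eigenfunctions would give, by (\ref{G}), an invariant function $G$ that contradicts Selberg's theorem when $\eps_0$ is small.

The group $\Gamma(M_0)/\Gamma(M)$ acts on the eigenspace by $F\mapsto\overline{\chi_\theta(\gamma)}\,F\circ\gamma$. Hence $\lambda$ is an eigenvalue on $L^2(\Gamma(M_0)\backslash\h,\chi_\theta\psi)$ for some congruence character $\psi$ of $\Gamma(M_0)$. By (C3) there are finitely many such $\psi$. For each of them $\chi_\theta\psi$ is nontrivial, so the bottom of its spectrum is positive.
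\end{proof}

\subsection*{Differences of translates}

For $x\in\Q$ and $\omega\in\cH$, put
$$
\cD_x\omega\ =\ \bsm1&x\\&1\esm^*\omega-\omega\ \in\ \cH^0.
$$

\begin{prop}\label{Ihara}
Let $\omega\in\cH$ be invariant under $\Gamma(M_0)$, and let $\ell\nmid6M_0$ be prime. If $\cD_{M_0/\ell}\,\omega\in\cC$, then $\omega$ is classical.
\end{prop}

\begin{proof}
\emph{Step 1. The group $\mathcal I$ of classes in $\cH^0/\cC$ fixed by $\SL(2,\Q_\ell)$ is finite.}

Let the class of $\theta$ lie in $\mathcal I$. It is fixed by $G(M)$ for every sufficiently divisible $M$ prime to $\ell$. The forms $\gamma^*\theta-\theta$, for $\gamma\in\Gamma(M)$, are finitely many elements of $\cC$. After enlarging $M$, we may therefore assume that the restriction of $\chi_\theta$ to some $\Gamma(M\ell^n)$ is invariant under conjugation by $\Gamma(M)$. The quotient $\SL(2,\Z/\ell^n\Z)$ has trivial Schur multiplier, so this restriction extends to a character $\chi_1$ of $G_1(M)$. In the same way, enlarging $M$ again, we find a character $\chi_2$ of $G_2(M)$ that agrees with $\chi_\theta$ on a congruence subgroup.

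Now $\chi_1/\chi_2$ is a congruence character of $G_0(M)$. Let $\psi_\theta$ be its component at $\ell$, a continuous character of the Iwahori subgroup of $\SL(2,\Z_\ell)$. By (C3), $\psi_\theta$ is independent of all choices, and $\theta\mapsto\psi_\theta$ is a homomorphism from $\mathcal I$ to a finite group. If $\psi_\theta=1$, then $\chi_1=\chi_2$ on $G_0(M)$ after a last enlargement of $M$. By (C1), these characters extend to a character of $G(M)$, which is trivial on some $G(M')$. So $\theta\in\cC$, and the homomorphism is injective.

\emph{Step 2. The class of $\omega$ in $\cH/\cC$ is fixed by $\SL(2,\Q)$.}

The components of $\bsm1&M_0/\ell\\&1\esm$ away from $\ell$ fix $\omega$. By hypothesis, its component at $\ell$ then fixes the class of $\omega$. This element and $\SL(2,\Z_\ell)$ generate $\SL(2,\Q_\ell)$, so the class is fixed by that group. Since $\SL(2,\Q_\ell)$ is normal in $\SL(2,\mathbb A_f)$, the class of $g^*\omega-\omega$ lies in $\mathcal I$ for every $g\in\SL(2,\Q)$. By Step 1, the orbit of the class of $\omega$ is finite. But $\SL(2,\Q)$ has no proper subgroup of finite index.

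\emph{Step 3. Write $\omega=k\omega_\eta+\theta$ with $\theta\in\cH^0$. Then $\theta\in\cC$.}

By Step 2, the class of $\theta$ is fixed by $\SL(2,\Z)$. So on some $\Gamma(M)$ with $12\mid M$, the character $\chi_\theta$ is invariant under conjugation by $\SL(2,\Z)$. All characters of $\SL(2,\Z)$ are trivial on $\Gamma(12)$. By the inflation-restriction sequence and (C2), the group $\Gamma(M)$ thus has at most two invariant characters. These are the trivial one and
$$
I+M(x_{ij})\ \mapsto\ (-1)^{x_{11}+x_{12}+x_{21}},
$$
whose invariance is checked on the two standard generators, using $x_{11}\equiv x_{22}$ mod $2$. Both are congruence characters.

\emph{Step 4. We have $2k\in\Z$.}

Consider
$$
F(z)\ =\ \left(\frac{\eta(4z)}{\eta(z)}\right)^{2k}\ =\ e\left(\frac{kz}{4}\right)\big(1+2k\,e(z)+\cdots\big).
$$
Its absolute value is $\Gamma_0(4)$-invariant. With $g=\bsm2&\\&1/2\esm$, we have $\frac1{2\pi}d\arg F=k(g^*\omega_\eta-\omega_\eta)$, which lies in $\cC$ by Steps 2 and 3. Hence $F$ is invariant under a congruence subgroup. It follows that $k$ is rational, and so are the coefficients of $F$. By (C4), applied to the product of $F$ with a large power of $\eta^{24}$, they have bounded denominators. Some positive power of $F$ has integer coefficients. By Gauss's lemma for power series, so does $F$, and thus $2k\in\Z$.
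\end{proof}

\subsection*{Isolating one dilate}

Let $\omega=\omega_h$ and
$$
\theta_*\ =\ \cD_{N/\ell_1}\cD_{N/\ell_2}\,\omega.
$$
We claim that $\theta_*\notin\cC$. The form $\theta_1=\cD_{N/\ell_1}\omega$ has level $N\ell_1^2$, and $\cD_{N\ell_1^2/\ell_2}\theta_1$ is a sum of translates of $\theta_*$. Note that $\ell_1,\ell_2\ge5$. If $\theta_*$ were in $\cC$, Proposition \ref{Ihara} would show that $\theta_1$ is classical. Being closed, $\theta_1$ would lie in $\cC$, and a second application of the proposition would show that $\omega$ is classical. This proves the claim, and Lemma \ref{small ev}(2) gives $\lambda(\theta_*)>0$.

The form attached to $h^*$ is $\theta=\sum\epsilon_rg_r^*\omega$, where $g_r(z)=rz+b_r$. We have $\cD_xg_r^*\omega=g_r^*\cD_{rx}\omega$, and $\cD_{rx}\omega$ depends only on $rx$ mod $N$. Let $r_0=\ell_1^{i_0}\ell_2^{j_0}$ be the element of $R$ for which $(i_0,j_0)$ is lexicographically smallest. Choose $n\ge j_0$ with $\ell_2^n\equiv1$ mod $\ell_1$, and put
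$$
x_1\ =\ \frac{N\ell_2^n}{r_0\ell_1},\qquad x_2\ =\ \frac{N}{r_0\ell_2}.
$$
Let $r=\ell_1^i\ell_2^j$ be another element of $R$. If $i>i_0$, then $rx_1\in N\Z$. Otherwise $i=i_0$ and $j>j_0$, so that $rx_2\in N\Z$. Since the two difference operators commute,
$$
\cD_{x_1}\cD_{x_2}\theta\ =\ \epsilon_{r_0}\,g_{r_0}^*\theta_*.
$$
If $\lambda(\theta)<\eps\le\eps_0/16$, then (\ref{lambda inv}) and two applications of Lemma \ref{small ev}(1) give $\lambda(\theta_*)<256\eps$. The theorem follows with $\lambda_0=\min(\eps_0/16,\ \lambda(\theta_*)/256)$.

\section{Proof of Theorem \ref{main thm}}

Let $\omega=\omega_h$. Fix $\ell_1,\ell_2$ and $\lambda_0$ as in Theorem \ref{gap thm}, and put $P=\ell_1\ell_2$. Fix $\vartheta\in(1/2,1)$ with $\vartheta(1-\vartheta)\le\lambda_0$, and put $\delta=(1-\vartheta)/10$. Implied constants may depend on these choices and on $h,N,\tau,\mu,\nu$, but not on $X$ or $\rho$. We assume throughout that $X$ is large.

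\subsection*{Parameters}

Set
$$
B=\big\lceil(\log X)^{1/4}\big\rceil,\qquad j=\left\lceil\frac{10\log X}{\delta\log B}\right\rceil,\qquad\beta=\rho^{3j},\qquad Y=\big\lceil\beta^{-1/\delta}\big\rceil.
$$
Since $\log Y\ll\log(1/\rho)\log X/\log\log X$, it suffices to prove that $\abs{\cK(c)}\ge\rho$ for at most $Y^3$ moduli $c\le X$. Suppose that this fails. Then $Y^3\le X$, which forces $\rho^{-2}\le B$. Also $\log Y\ge j$, so that $\log X=Y^{o(1)}$.

Let $L$ be the largest power of $P$ with $L\le Y^\delta$. It has $\gg j^2$ divisors. From these we can form $n\gg j^2/B$ disjoint sets of $B$ elements each, and then
\begin{align}\label{j over n}
\frac jn\ \le\ \frac1{2B}\ \le\ \frac{\rho^2}{2}.
\end{align}

Write each of the moduli under consideration as $qc$, where $q$ divides a power of $P$ and $(c,P)=1$. There are $O(\log^3X)$ choices for $q$ and for a dyadic interval $(Z,2Z]$ containing $c$. One of these choices accounts for at least $Y^2$ moduli. We fix it, so that
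$$
Z\ge Y^2,\qquad qZ\le X,
$$
and we keep a set $\cQ$ of exactly $Y$ of the corresponding integers $c$. Thus $\abs{\cK(qc)}\ge\rho$ for all $c\in\cQ$. As $q\equiv1$ mod $N$, we also have $c\equiv c_0$ mod $N$.

\subsection*{Arcs and their dilates}

Let $\mathfrak A=\Gamma(N)\infty$ and $\mathfrak B=\Gamma(N)\tau\infty$. We regard these two sets of cusps as disjoint, even if they coincide as subsets of $\partial\h$. For a cusp $\fc$ in either set, choose $\sigma_\fc$ with $\sigma_\fc\infty=\fc$, in $\Gamma(N)$ or in $\Gamma(N)\tau$ respectively. It is unique up to right multiplication by $U$.

An \emph{arc} is a pair $\be=(\fa,\fb)\in\mathfrak A\times\mathfrak B$ of distinct points. Write $\sigma_\fa^{-1}\sigma_\fb=\bsm a&*\\c&d\esm$, and call $c$ the \emph{denominator} of the arc. Then
$$
\sigma_\fa^{-1}\fb\ =\ \frac ac,\qquad\sigma_\fb^{-1}\fa\ =\ -\frac dc.
$$
The $\Gamma(N)$-orbits of arcs of denominator $c>0$ correspond to the elements of $\Omega(c)$. The summand in (\ref{K def}) is the $\Gamma(N)$-invariant function
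$$
K(\fa,\fb)\ =\ e\left(\int_\fb^\fa\omega+\frac\mu N\,\sigma_\fa^{-1}\fb-\frac\nu N\,\sigma_\fb^{-1}\fa\right).
$$

Put $\Gamma'=\Gamma(NPL)$ and $\Gamma''=\Gamma(NPLq)$. Let $\cE$ be the union of the $\Gamma'$-orbits of the arcs
\begin{align}\label{basic arcs}
(\infty,\ a/c),\qquad c\in\cQ,\quad(a,c)=1,\quad a\equiv a_0\bmod N,\quad P\mid a.
\end{align}
The natural map from $\Gamma'\backslash\cE$ to $\bigcup_{c\in\cQ}\Omega(c)$ is exactly $L$-to-one.

For $r\mid L$ and $b\in(\Z/q\Z)^\times$, let
$$
g_{r,b}\ =\ \bpm r&Nb\\&q\epm.
$$
This matrix is congruent to $I$ mod $N$, and every divisor of its determinant is congruent to $1$. So it preserves $\mathfrak A$ and $\mathfrak B$. Moreover $g_{r,b}\Gamma''g_{r,b}^{-1}\subset\Gamma(N)$.

For $\gamma\in\Gamma'$ and fixed $r$, there is a permutation $b\mapsto b'$ of $(\Z/q\Z)^\times$ such that
\begin{align}\label{permute}
g_{r,b}\,\gamma\ \in\ \Gamma(N)\,g_{r,b'}.
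\end{align}
Indeed, $g_{r,b}=g_{1,b}\bsm r&\\&1\esm$, and the conjugate of $\gamma$ by $\bsm r&\\&1\esm$ lies in $\Gamma(NP)$. This group permutes the row lattices $\{(x,y):y\equiv Nbx\bmod q\}$ of the matrices $g_{1,b}$. Two integer matrices of positive determinant that are congruent to $I$ mod $N$ and have the same row lattice differ by an element of $\Gamma(N)$ on the left.

The first lemma says that many dilates are biased simultaneously.

\begin{lm}\label{amplify}
There are $b\in(\Z/q\Z)^\times$ and disjoint sets $\Lambda_1,\dots,\Lambda_j$, each consisting of $B$ divisors of $L$, such that
$$
\E_{\be\in\Gamma''\backslash\cE}\ \prod_{i=1}^j\Big|\E_{r\in\Lambda_i}K(g_{r,b}\,\be)\Big|^2\ \ge\ \beta.
$$
\end{lm}

\begin{proof}
The matrix $g_{r,b}$ maps the arc (\ref{basic arcs}) to
$$
\left(\infty,\ \frac{ra+Nbc}{qc}\right).
$$
This fraction is reduced, because $P\mid a$ and $(c,P)=1$. Its numerator is congruent to $ra$ mod $Nc$, and multiplication by $r$ permutes the classes that parametrize $\Omega(c)$. For fixed $a$, the numerator runs through $(\Z/q\Z)^\times$ as $b$ does. So the image is uniformly distributed on $\Omega(qc)$.

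By (\ref{permute}), the function $\be\mapsto\E_bK(g_{r,b}\be)$ is $\Gamma'$-invariant. Its average over the arcs of denominator $c$ in $\Gamma''\backslash\cE$ is therefore $\cK(qc)$, for every $r\mid L$. By the Cauchy--Schwarz inequality, every nonempty set $\Lambda$ of divisors of $L$ satisfies
$$
\E_{\be,\,b}\Big|\E_{r\in\Lambda}K(g_{r,b}\be)\Big|^2\ \ge\ \rho^2.
$$

If $y_1,\dots,y_n\in[0,1]$ have mean $\bar y$, then the mean of $y_{i_1}\cdots y_{i_j}$ over distinct indices is at least $\max(\bar y-j/n,0)^j$, as one sees by choosing the indices one at a time. For each $(\be,b)$, apply this to the numbers $\abs{\E_{r\in\Lambda}K(g_{r,b}\be)}^2$, where $\Lambda$ runs over our $n$ disjoint sets. By Jensen's inequality and (\ref{j over n}), the left side of the lemma has average at least $(\rho^2/2)^j\ge\beta$ over all choices of $b$ and of $j$ of these sets.
\end{proof}

We fix such $b$ and $\Lambda_1,\dots,\Lambda_j$, and write $g_r=g_{r,b}$. Next we separate the contributions of the two endpoints of an arc. Let $\Theta_r$ be a primitive of the closed form $\theta_r=g_r^*\omega-\omega$. For a cusp $\fc$ and a point $\xi\in\partial\h\setminus\{\fc\}$, let $\Theta_r(\fc,\xi)$ be the limit of $\Theta_r$ at $\fc$ along the geodesic coming from $\xi$. Define
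$$
\alpha_r(\fc,\xi)\ =\ e\left(\Theta_r(\fc,\xi)+\frac{\mu_\fc}{N}\,\sigma_{g_r\fc}^{-1}\,g_r\xi\right),
$$
where $\mu_\fc=\mu$ for $\fc\in\mathfrak A$ and $\mu_\fc=\nu$ for $\fc\in\mathfrak B$. Then
\begin{align}
K(g_r\fa,g_r\fb)\ &=\ e\left(\int_\fb^\fa\omega\right)\alpha_r(\fa,\fb)\,\overline{\alpha_r(\fb,\fa)},\label{factor}\\
\alpha_r(\gamma\fc,\gamma\xi)\ &=\ \chi_{\theta_r}(\gamma)\,\alpha_r(\fc,\xi)\qquad(\gamma\in\Gamma'').\label{equivariance}
\end{align}
The first factor on the right of (\ref{factor}) does not depend on $r$.

\begin{lm}\label{Lipschitz}
If $\fc$ is an endpoint of an arc in $\cE$, then the function $x\mapsto\alpha_r(\fc,\sigma_\fc x)$ on $\R$ has Lipschitz constant $O(L)$.
\end{lm}

\begin{proof}
The matrix $\sigma_{g_r\fc}^{-1}g_r\sigma_\fc$ acts as an affine map of slope $t=w^2/(rq)$, where $w$ is the greatest common divisor of the first column of $g_r\sigma_\fc$. By (\ref{cusp exp}), the form $\sigma_\fc^*\theta_r$ equals $\kappa(t-1)\,dx$ up to an exponentially decaying term, with $\kappa=\kappa_I$ or $\kappa_\tau$. So our function is a constant multiple of
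$$
e\big((\kappa(t-1)+\mu_\fc t/N)\,x\big).
$$
For the two endpoints of (\ref{basic arcs}) we have $w=r$ and $w=1$, whatever the value of $b$. By (\ref{permute}), the same holds for all arcs in $\cE$. Hence $t\le L$.
\end{proof}

\subsection*{A graph in the hyperbolic plane}

Put $D=\lfloor Z/Y\rfloor$, so that $D\ge Y$. A \emph{vertex} is a pair $u=(\fc,J)$, where $\fc$ is an endpoint of an arc in $\cE$ and
$$
J\ =\ \sigma_\fc\left[\frac lD,\frac{l+1}D\right)\ \subset\ \partial\h\qquad(l\in\Z).
$$
We attach to $u$ the point $z_u=\sigma_\fc((l+i)/D)\in\h$ and the numbers $\alpha_r(u)=\alpha_r(\fc,\sigma_\fc(l/D))$. None of this depends on the choice of $\sigma_\fc$. The group $\Gamma'$ acts freely on the set $\cV$ of vertices, and
\begin{align}\label{vertex count}
\abs{\Gamma'\backslash\cV}\ \ll\ DL^3,\qquad\abs{\Gamma''\backslash\cV}\ \ll\ D(Lq)^3\ \le\ X^4.
\end{align}
An arc $(\fa,\fb)\in\cE$ joins the vertex $(\fa,J)$ with $\fb\in J$ to the vertex $(\fb,J')$ with $\fa\in J'$.

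For any two vertices, define
$$
\Psi(u,u')\ =\ \prod_{i=1}^j\Big|\E_{r\in\Lambda_i}\alpha_r(u)\overline{\alpha_r(u')}\Big|^2\ \in\ [0,1].
$$
Suppose that $\be$ joins $u$ and $u'$. By (\ref{factor}) and Lemma \ref{Lipschitz}, $\Psi(u,u')$ differs from the product in Lemma \ref{amplify} by $O(jL/D)$. This is $o(\beta)$, because $\beta\ge Y^{-\delta}$. Hence the mean of $\Psi$ over $\Gamma''\backslash\cE$ is at least $3\beta/4$.

We now remove the arcs that lie in clusters. Let $\mathcal F$ be the set of reduced fractions with denominator in $\cQ$, and put
$$
H\ =\ \beta^{-1}\log^2X.
$$
Call a point of $\mathcal F$ \emph{crowded} if more than $H$ other points of $\mathcal F$ lie within $1/(YZ)$ of it. For $c,c'\in\cQ$, the number of pairs $(a,a')$ with $0\le a<c$ and
$$
0\ <\ \abs{\frac ac-\frac{a'}{c'}}\ \le\ \frac1{YZ}
$$
is at most $2cc'/(YZ)\le8Z/Y$. Indeed, $ac'-a'c$ is a nonzero multiple of $(c,c')$, and each such multiple arises from $(c,c')$ pairs. So there are at most $8YZ/H$ crowded points in $[0,1)$.

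Delete from $\cE$ every arc $(\fa,\fb)$ for which $\sigma_\fa^{-1}\fb$ or $\sigma_\fb^{-1}\fa$ is crowded. Each crowded point mod $1$ accounts for at most $2N$ elements of $\bigcup_{c\in\cQ}\Omega(c)$. By (\ref{Omega size}), this union has $\gg YZ/\log X$ elements. The proportion of deleted arcs is therefore $O(\beta/\log X)$.

The remaining arcs are the edges of a locally finite, $\Gamma'$-invariant graph on $\cV$. We write $u\sim u'$ for adjacency. From (\ref{vertex count}) and $\abs{\Gamma'\backslash\cE}\gg LYZ/\log X$, we obtain
$$
\E_{u\in\Gamma''\backslash\cV}\ \sum_{u'\sim u}\Psi(u,u')\ \gg\ \beta\,\frac{\abs{\Gamma'\backslash\cE}}{\abs{\Gamma'\backslash\cV}}\ \gg\ \frac{\beta\,Y^2}{L^2\log X}.
$$
For large $X$, this gives
\begin{align}\label{edge bias}
\E_{u\in\Gamma''\backslash\cV}\ \sum_{u'\sim u}\Psi(u,u')\ \ge\ Y^{2-4\delta}.
\end{align}

\begin{lm}\label{walks}
Let $m\ge1$, and let $W(u,u')$ be the number of walks of length $2m$ from $u$ to $u'$. Then
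$$
W(u,u')\ \le\ Y^{(2\vartheta+2\delta)2m}\,e^{-\vartheta\dist(z_u,z_{u'})},
$$
and $W(u,u')=0$ if $\dist(z_u,z_{u'})>5m\log Y$.
\end{lm}

\begin{proof}
Let $v=(\fc,J)$ and $v'=(\fc',J')$ be adjacent, and write $\sigma_\fc^{-1}\sigma_{\fc'}=\pm\bsm a&*\\c&d\esm$ with $c\in\cQ$. By construction,
$$
\sigma_\fc^{-1}z_v\ =\ \frac ac+\frac{x+i}{D},\qquad\sigma_{\fc'}^{-1}z_{v'}\ =\ -\frac dc+\frac{x'+i}{D},
$$
with $x,x'\in[-1,0]$. Hence
$$
\sigma_\fc^{-1}z_{v'}\ =\ \frac ac-\frac{D}{c^2(x'+i)}.
$$
This point has imaginary part $\asymp1/(YZ)$ and real part $a/c+O(1/(YZ))$. It follows that $\dist(z_v,z_{v'})\le2\log Y+O(1)$, which proves the second assertion. Distinct neighbours of $v$ give distinct fractions $a/c$, and none of these is crowded. So a ball of radius $1$ contains $z_{v'}$ for only $O(H)$ neighbours $v'$ of $v$.

Let $g\in\SL(2,\R)$ and $\phi(z)=(\im gz)^\vartheta$. The value of $\phi$ at a point is comparable to its integral over the unit ball about that point. By the previous paragraph and (\ref{ball}),
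$$
\sum_{v'\sim v}\phi(z_{v'})\ \ll\ H\int_{B(z_v,\,2\log Y+O(1))}\phi\ \ll\ HY^{2\vartheta}\phi(z_v).
$$
For large $X$, the left side is thus at most $Y^{2\vartheta+2\delta}\phi(z_v)$, for all $v$ and $g$. Iterating $2m$ times gives
$$
W(u,u')\,\phi(z_{u'})\ \le\ Y^{(2\vartheta+2\delta)2m}\,\phi(z_u).
$$
Now choose $g$ with $gz_u=i$ and $gz_{u'}=ie^{\dist(z_u,z_{u'})}$.
\end{proof}

\subsection*{Counting walks in two ways}

Take
$$
m\ =\ \left\lceil\frac{\log X}{\delta\log Y}\right\rceil,\qquad T_0\ =\ 5m\log Y.
$$
Then $T_0\le10\delta^{-1}\log X$, and so $e^{T_0}\le B^j$. We estimate
$$
\Sigma\ =\ \E_{u\in\Gamma''\backslash\cV}\ \sum_{u'\in\cV}W(u,u')\,\Psi(u,u')
$$
from below and from above.

Let $\br=(r_i,r_i')_{i\le j}$ run over $\prod_i\Lambda_i\times\Lambda_i$, and put
$$
\alpha_\br\ =\ \prod_{i=1}^j\alpha_{r_i}\overline{\alpha_{r_i'}},\qquad\theta_\br\ =\ \sum_{i=1}^j\big(g_{r_i}^*\omega-g_{r_i'}^*\omega\big),\qquad\chi_\br=\chi_{\theta_\br}.
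$$
Expanding the squares and using (\ref{equivariance}), we have
\begin{align}\label{expand}
\Psi(u,u')\ =\ \E_\br\,\alpha_\br(u)\overline{\alpha_\br(u')},\qquad\alpha_\br(\gamma u)\ =\ \chi_\br(\gamma)\,\alpha_\br(u)\quad(\gamma\in\Gamma'').
\end{align}

For the lower bound, consider the finite-dimensional space of functions on $\cV$ that transform by $\chi_\br$, with the inner product given by averaging over $\Gamma''\backslash\cV$. The adjacency operator $A$ is self-adjoint on this space, and $\alpha_\br$ is a unit vector. By the spectral theorem and convexity,
$$
\langle A^{2m}\alpha_\br,\alpha_\br\rangle\ \ge\ \langle A\alpha_\br,\alpha_\br\rangle^{2m}.
$$
We average over $\br$ and use convexity once more. With (\ref{edge bias}), this yields
\begin{align}\label{lower}
\Sigma\ \ge\ \Big(\E_\br\,\langle A\alpha_\br,\alpha_\br\rangle\Big)^{2m}\ \ge\ Y^{(2-4\delta)2m}.
\end{align}

For the upper bound, fix $u,u'\in\cV$ and $1\le T\le T_0+1$. Since $\Psi\ge0$, (\ref{expand}) gives
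$$
\sum_{\substack{\gamma\in\Gamma''\\ \dist(z_u,\gamma z_{u'})\le T}}\Psi(u,\gamma u')\ \ll\ \E_\br\ \Big|\sum_{\gamma\in\Gamma''}\overline{\chi_\br(\gamma)}\,\mathbf k_T(z_u,\gamma z_{u'})\Big|.
$$
The proportion of $\br$ with $r_i=r_i'$ for all $i$ is $B^{-j}$. For these we use Lemma \ref{count} with exponent $1$. Consider any other $\br$. The sets $\Lambda_i$ are disjoint, so $\theta_\br$ is a nonempty sum of terms $\pm g_r^*\omega$ with distinct $r$, and the signs add up to zero. As $g_r(z)=r(z/q)+Nb/q$, Theorem \ref{gap thm} and (\ref{lambda inv}) show that $\lambda(\theta_\br)\ge\lambda_0$. So Lemma \ref{count} applies with exponent $\vartheta$. Altogether, the last display is
$$
\ll\ D\big(B^{-j}e^T+e^{\vartheta T}\big)\ \ll\ De^{\vartheta T}.
$$

We combine this with Lemma \ref{walks}, splitting the range of distances into intervals of length $1$. Then we sum over $u'\in\Gamma''\backslash\cV$, using (\ref{vertex count}). The result is
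\begin{align}\label{upper}
\Sigma\ \ll\ X^4\,D\,T_0\,Y^{(2\vartheta+2\delta)2m}\ \ll\ X^6\,Y^{(2\vartheta+2\delta)2m}.
\end{align}
Since $2-2\vartheta=20\delta$, the bounds (\ref{lower}) and (\ref{upper}) imply $Y^{28\delta m}\ll X^6$. But $Y^{\delta m}\ge X$ by the choice of $m$. For large $X$ this is a contradiction, and Theorem \ref{main thm} is proved.

\section{Proof of Corollary \ref{Kloosterman cor}}

We first record the well-known estimate in the classical case.

\begin{lm}\label{classical}
Let $h$ be classical, and suppose that
\begin{align}\label{nonzero freq}
(\mu+N\kappa_I,\ \nu+N\kappa_\tau)\ \neq\ (0,0).
\end{align}
Then $\cK(c)\ll_\eps c^{-1/2+\eps}$.
\end{lm}

\begin{proof}
Let $M$ be a multiple of $24N$ such that $\chi_{h_0}$ is trivial on $\Gamma(M)$. Then all the numbers $M\kappa_\gamma$ are integers, and by (\ref{phi0}), $e(\phi_0(\gamma))$ depends only on $\gamma$ mod $M$. Fix $c$, and let $c_1$ be its odd part. By the explicit formula for the multiplier of $\eta$ and quadratic reciprocity, $e(\Phi(\gamma)/24)$ is the Jacobi symbol $(d/c_1)$ times a function of $\gamma$ mod $24$. So (\ref{symbol formula}) expresses $\abs{\Omega(c)}\cK(c)$ as a bounded linear combination of $O(1)$ sums
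$$
\sum\left(\frac d{c_1}\right)^{2k}e\left(\frac{\mu'a+\nu'd}{Mc}\right).
$$
Here $a$ and $d$ run mod $Mc$, the matrix $\gamma$ is fixed mod $M$, and $(\mu',\nu')$ is $M/N$ times the pair in (\ref{nonzero freq}). These are Kloosterman or Sali\'e sums with fixed integer frequencies, not both zero, and with a congruence condition to the fixed modulus $M$. They are $O(c^{1/2+\eps})$; see \cite[Ch.~2 and 4]{Iwa}.
\end{proof}

In this case only $O(\rho^{-3})$ moduli satisfy $\abs{\cK(c)}\ge\rho$. So the conclusion of Theorem \ref{main thm} holds for every admissible $h$, classical or not, as soon as (\ref{nonzero freq}) is satisfied.

Now let $\chi$ be a multiplier system of weight $k$ for $\Gamma\supset\Gamma(N)$, with $N\ge3$. For $c>0$, the multiplier of $\eta^{2k}$ is $e(k\Phi(\gamma)/12-k/4)$. The quotient of $\chi$ by this multiplier system is a unitary character of $\Gamma$. Since $\Gamma(N)$ is free, its restriction to $\Gamma(N)$ is the exponential of a real cohomology class.

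Every such class is represented by $\re(h_0\,dz)$ for some modular form $h_0$ with real constant terms. To see this, match the periods around the punctures by a differential of the third kind, and then match the remaining periods by a holomorphic differential. Put $h=kE_2/12+h_0$.

Let $\tau\in\Gamma$. By (\ref{phi0}) and (\ref{symbol formula}), there is a constant $\epsilon_\tau$ of modulus $1$ such that
$$
\overline{\chi(\gamma)}\ =\ \epsilon_\tau\,e\left(\cS_h\left(\frac ac\right)-\frac{\kappa_Ia+\kappa_\tau d}{c}\right)\qquad(\gamma\in\Gamma(N)\tau,\ c>0).
$$
This gives the following form of Vardi's identity, in which we display the dependence on $\tau$:
$$
S(m,n;c,\chi)\ =\ \frac1{N^2}\sum_{\tau\in\Gamma(N)\backslash\Gamma}\epsilon_\tau\abs{\Omega_\tau(c)}\,\cK_\tau(c).
$$
The frequencies in $\cK_\tau$ are
$$
\mu=N(m-\alpha-\kappa_I),\qquad\nu=N(n-\alpha-\kappa_\tau).
$$
They are integers, because the summand of $S(m,n;c,\chi)$ is unchanged when $\gamma$ is multiplied by an element of $U$ on either side. The hypothesis on $(m,n)$ is exactly (\ref{nonzero freq}).

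By (\ref{Omega size}), we have $\abs{S(m,n;c,\chi)}\le C_1\varphi(c)\max_\tau\abs{\cK_\tau(c)}$ for a constant $C_1\ge2$. Apply Theorem \ref{main thm}, or Lemma \ref{classical}, to each $\tau$, with
$$
\rho\ =\ C_1^{-1}(\log X)^{-\eps/(2C)},
$$
where $C$ is the largest of the constants that occur. The number of exceptional moduli is at most $X^{\eps/2+o(1)}$, and the corollary follows with $\delta=1/(2C)$.

\section{Proof of Theorem \ref{equi thm}}

Given countably many negligible sets, a diagonal argument produces a negligible set that contains all but finitely many elements of each. By Weyl's criterion, it is therefore enough to prove the following: for each nontrivial character of the target group and each $\rho>0$, the normalized Weyl sum is less than $\rho$ in absolute value outside a negligible set.

\subsection*{Part (1)}

Let $h$ be the admissible function whose symbol is $\cS$, and let $\Gamma(N)\subset\Gamma$. For $(l_1,l_2)\in\Z^2\setminus\{0\}$, the average of
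$$
e\left(l_1\frac ac+l_2\,t\,\cS\left(\frac ac\right)\right)
$$
is a convex combination of the sums (\ref{K def}) formed with $l_2th$, with $\tau\in\Gamma$ and with $(\mu,\nu)=(Nl_1,0)$. Put $\kappa=\vol(\Gamma\backslash\h)/4\pi$. By (\ref{kappa Gamma}), the pair in (\ref{nonzero freq}) is
$$
N\,(l_1+l_2t\kappa,\ l_2t\kappa),
$$
which is not zero. So Theorem \ref{main thm} or Lemma \ref{classical} applies.

\subsection*{Part (2)}

Let $M$ be any multiple of $pN_E$, and let $a_\ell$ denote the Hecke eigenvalues of $f$. We claim that there is a prime $\ell\equiv1$ mod $M$ for which
$$
u_M\ =\ a_\ell-\ell-1
$$
is prime to $p$. Otherwise, by Chebotarev's theorem, the absolute Galois group of $\Q(e(1/M))$ acts unipotently on $E[p]$. Its fixed space is then nonzero and Galois stable, so it acts trivially. The Galois group of $\Q$ thus acts through an abelian quotient. It preserves the eigenlines of complex conjugation, contrary to irreducibility.

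In the Hecke relation
$$
a_\ell\,[x]^\pm\ =\ [\ell x]^\pm+\sum_{b\bmod\ell}\left[\frac{x+Mb}{\ell}\right]^\pm,
$$
all the cusps on the right are $\Gamma(M)$-equivalent to $x$. Hence, for every $x\in\Q$, the pair $u_M([x]^+,[x]^-)$ is the period of an element of $\Gamma(M)$. In particular $u[x]^\pm\in\Z$ for $u=u_{pN_E}$, so the symbols are $p$-integral.

We have $[x]^\pm=\cS_{h^\pm}(x)$, where $h^+=2\pi if/\Omega^+$ and $h^-=2\pi f/\Omega^-$. The nontrivial Weyl sums are therefore the averages of $e(\cS_h(a/c))$, for
$$
h\ =\ \frac{u}{p^n}\big(l^+h^++l^-h^-\big),\qquad(l^+,l^-)\in\Z^2\setminus p^n\Z^2.
$$
They are convex combinations of sums (\ref{K def}) with $\mu=\nu=0$. It remains to check that $h$ is not classical.

If it were, its periods on some $\Gamma(M)$ would be integers, and then $u_M\cS_h(x)\in\Z$ for all $x\in\Q$. The period lattice of $f$ is stable under complex conjugation. So the pairs $([\gamma\infty]^+,[\gamma\infty]^-)$, for $\gamma\in\Gamma_0(N_E)$, form a subgroup of index at most $2$ in $\Z^2$. We would obtain $p^n\mid2uu_Ml^\pm$ for both signs, which is false. Hence Theorem \ref{main thm} applies, and the proof is complete.

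\end{document}
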